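\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{atheorem}{Theorem}[section]
\newtheorem{acoro}[atheorem]{Corollary}
\newtheorem{aprop}[atheorem]{Proposition}
\newtheorem{aremark}[atheorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\Kb}{{\bar K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Loc}{\mathrm{Loc}}
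\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tpi}{\widetilde{\pi}}

\begin{document}
\setcounter{secnumdepth}{3}
\setcounter{tocdepth}{2}

\title[Langlands duality for non-Haken 3-manifolds]{Langlands duality for character stacks of non-Haken 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented $3$-manifold and let $G$ be a complex semisimple group. Safronov conjectured that the BPS cohomology of the stack of $G$-local systems on $M$ does not change when $G$ is replaced by its Langlands dual. We prove this for $SL_2$ and $PGL_2$ whenever $M$ is non-Haken, and we show that the whole Donaldson--Thomas cohomology is then the same for the two groups. The proof rests on an identity that holds in every rank. It equates a weighted number of lifts of an isolated mod $p$ representation of $\pi_1(M)$ with a number of representations of a cyclic cover of degree $p$. We deduce it from a localization theorem for intersection numbers, proved by means of vanishing cycles in characteristic $p$.
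\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed connected oriented $3$-manifold with fundamental group $\pi$. In 2006, Kapustin and Witten \cite{KW} interpreted the geometric Langlands correspondence as a duality between four-dimensional gauge theories with Langlands dual groups $G$ and $G^\vee$. Such a theory attaches a vector space to $M$, and two mathematical models for this space have been proposed. The first is the skein module, for which the duality was conjectured by Ben-Zvi, Gunningham, Jordan and Safronov \cite{Jor}. The second is the Donaldson--Thomas cohomology of the character stack $\Loc_G(M)=[\Hom(\pi,G)/G]$, a variant of the complex Floer homology of Abouzaid and Manolescu \cite{AM}. It has a finite-dimensional primary part, the BPS cohomology. Safronov conjectured that the BPS cohomologies for $G$ and $G^\vee$ are isomorphic (see \cite{BDIKP}, \cite{Dav}). Gunningham and Safronov \cite{GS} have recently related the two models.

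The published evidence comes from Seifert manifolds. Kaubrys \cite{Kau} proves the duality for the $3$-torus and $G=SL_n$ with $n$ prime. Kinjo \cite{Kin} reduces the Seifert case to a two-dimensional statement. On the skein side, \cite{Jor} treats the product of a surface and a circle for $G=SL_2$. Kojima and Tachikawa \cite{KT} compare the numbers of homomorphisms to dual groups when $\pi$ is a finite subgroup of $SU(2)$. We know of no earlier proof of Safronov's conjecture for $SL_2$ and a hyperbolic manifold with $H^1(M,\ZZ/2)\neq0$.

The difficulty is visible when all representations are rigid. The conjecture then says that $\pi$ has as many irreducible representations in $SL_2(\CC)$ as in $PGL_2(\CC)$. A representation in $PGL_2(\CC)$ lifts only if its class $w_2\in H^2(M,\ZZ/2)$ vanishes, and then it usually has $|H^2(M,\ZZ/2)|$ lifts. So the representations must be spread almost evenly over the values of $w_2$, with an exact error term. There is no natural map between the sets attached to two different values.

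In this article, we prove the conjecture for $SL_2$ and all non-Haken manifolds. We compare the values of $w_2$ in characteristic $2$, where the sign that distinguishes them disappears. If $M$ is non-Haken, all representations are integral, so none of them is lost in the reduction. As in the work of Curtis \cite{Cur}, the numbers to be compared are intersection numbers attached to a Heegaard splitting. The ambient variety has bad reduction at $2$ along the locus of induced representations, and its vanishing cycles produce the error term.

\subsection{Main theorems}
We call $M$ non-Haken if it is irreducible and contains no two-sided incompressible surface of positive genus. If the exterior of a knot contains no closed essential surface, then all but finitely many surgeries on the knot are non-Haken \cite{Hat}. The figure-eight knot already gives infinitely many hyperbolic examples with $H^1(M,\ZZ/2)\neq 0$.

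\subsubsection{Character stacks}
Let $G$ be $SL_2$ or $PGL_2$. The stack $\Loc_G(M)$ has a $(-1)$-shifted symplectic enhancement \cite{PTVV}. Reidemeister torsion trivializes its virtual canonical bundle, and the trivial square root is its standard orientation \cite{NS}. These data define a perverse sheaf $\varphi$ on $\Loc_G(M)$ \cite{BBBJ}. The cohomology $H^*(\Loc_G(M),\varphi)$ is a graded module over
\[A=H^*(BSL_2,\QQ)=H^*(BPGL_2,\QQ).\]
The BPS cohomology is the cohomology of the zeroth perverse direct image of $\varphi$ on the character variety. When this variety is finite, it equals $H^0(\Loc_G(M),\varphi)$.

\begin{atheorem}\label{main}
Suppose that $M$ is non-Haken. There is an isomorphism of graded $A$-modules
\[H^*(\Loc_{SL_2}(M),\varphi)\cong H^*(\Loc_{PGL_2}(M),\varphi).\]
In particular, the BPS cohomologies of the two stacks are isomorphic.
\end{atheorem}

The character schemes are not assumed to be reduced, and the abelian representations are not assumed to be infinitesimally rigid.

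\begin{acoro}\label{skein}
Suppose that $M$ is non-Haken.
\begin{enumerate}
\item The completed generic skein modules of $M$ (see \cite{GS}) for $SL_2$ and for $PGL_2$ have the same dimension.
\item If $H^1(M,\ad\rho)=0$ for all $\rho:\pi\to PGL_2(\CC)$, then $\pi$ has equally many conjugacy classes of irreducible representations in $SL_2(\CC)$ and in $PGL_2(\CC)$.
\end{enumerate}
\end{acoro}

\subsubsection{Transfer to a cyclic cover}\label{setup}
Now let $M$ be arbitrary, let $p$ be a prime and let $\gamma\in H^1(M,\ZZ/p)$ be non-zero. Let $\tM\to M$ be the associated cyclic cover and $\tpi$ its fundamental group. Let
\[c_\gamma\in H_1(M,\ZZ)\]
be the Poincar\'e dual of the Bockstein $\beta\gamma\in H^2(M,\ZZ)$. It is killed by $p$. Hence $\det\rho(c_\gamma)$ is a $p$-th root of unity for each representation $\rho$ of $\pi$.

Let $\Hilb_n(\pi)$ be the scheme of $n$-dimensional representations of $\pi$ equipped with a cyclic vector. Induction defines a morphism $\Ind:\Hilb_{n/p}(\tpi)\to\Hilb_n(\pi)$, whose source is empty by convention if $p\nmid n$. A semisimple representation $\bar\rho:\pi\to GL_n(\bar{\mathbb{F}}_p)$ is called isolated if it is an isolated point of the character variety over $\bar{\mathbb{F}}_p$. After fixing a $p$-adic valuation on $\CC$, we let $\Hilb_n(\pi)_{\bar\rho}$ be the open and closed locus of representations whose semisimplified reduction is $\bar\rho$. We write $\nu$ for the Behrend function of a complex scheme and $d\chi$ for integration against the Euler characteristic.

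\begin{atheorem}\label{transfer}
For every $n\geq1$ and every isolated $\bar\rho$, we have
\[\int_{\Hilb_n(\pi)_{\bar\rho}}\det\rho(c_\gamma)\,\nu\,d\chi=(-1)^{n-n/p}\int_{\Ind^{-1}(\Hilb_n(\pi)_{\bar\rho})}\nu\,d\chi .\]
Both integrals are over complex points. On the right, $\nu$ is the Behrend function of $\Hilb_{n/p}(\tpi)$. The right-hand side is zero if $p\nmid n$.
\end{atheorem}

This is a three-dimensional analogue of the endoscopic identities in topological mirror symmetry \cite{HT}, \cite{MS}. If $\bar\rho$ is irreducible, it takes a form that recalls Carayol's lemma on the characters of congruent modular forms \cite{Car}. Let $m(\rho)$ be the length of the complex character scheme at $\rho$.

\begin{acoro}\label{carayol}
Let $\bar\rho$ be isolated and irreducible. The sum of $m(\rho)\det\rho(c_\gamma)$ over the lifts $\rho$ of $\bar\rho$ is zero if $\bar\rho$ is not induced from $\tpi$. If $\bar\rho=\Ind\,\bar\sigma$, it equals the sum of $m(\sigma)$ over the lifts $\sigma$ of $\bar\sigma$.
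\end{acoro}

\begin{aremark}\normalfont
The hypothesis of Theorem \ref{main} serves only to make the rank two character scheme finite over the $2$-adic integers. Our method needs this finiteness. We make no claim about Safronov's conjecture without it, or for other groups.
\end{aremark}

\subsection{Some auxiliary results}
Two ingredients of the proof do not involve character stacks.

\subsubsection{Localization}
Let $S$ be smooth over a $p$-adic ring, with an action of $\mu_p$. Let $F$ be an invariant unit whose critical locus modulo $p$ is the fixed locus. If $F$ has $p$-th roots $y_1,y_2$ on two subschemes of half dimension, their intersection can be counted with the weight $y_2/y_1$. Under suitable hypotheses, Theorem \ref{loc} computes this number on the fixed locus, up to explicit signs.

\subsubsection{A parity formula}
For $p=2$, these signs are semi-characteristics of local systems on $\tM$ in characteristic $2$. Proposition \ref{parity} evaluates them. Formulas of this kind are classical for constant coefficients \cite{Lee}.

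\subsection{Outline of the article}
In Section \ref{prelim}, we recall the schemes $\Hilb_n(\pi)$ and prove the finiteness statement for non-Haken manifolds. In Section \ref{secloc}, we prove the localization theorem. In Section \ref{sectransfer}, we apply it to a Heegaard splitting and obtain Theorem \ref{transfer}. In Section \ref{secdual}, we compute the local contributions to the Donaldson--Thomas cohomology and deduce Theorem \ref{main}. Appendix \ref{A} contains the parity formula.

\section{Representations with a cyclic vector}\label{prelim}
A cyclic vector removes the automorphisms of reducible representations. This use of a framing follows Joyce and Song \cite{JS}.

\subsection{Notation}
\subsubsection{}
Let $k=\bar{\mathbb{F}}_p$, let $\ooo=W(k)[\zeta_p]$ and let $K$ be its fraction field. We fix an isomorphism $\Kb\cong\CC$. We write $\mu_p$ for the group scheme over $\ooo$, and $\mu$ for the cyclic group $\mu_p(\ooo)$. The dimension of a smooth $\ooo$-scheme means its relative dimension. We write $h^i$ for $\dim H^i$.

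\subsubsection{Behrend functions}
We use the following results of \cite{Beh} and \cite{BF}.
\begin{enumerate}
\item[(B1)] A smooth morphism of relative dimension $m$ multiplies $\nu$ by $(-1)^m$. This defines $\nu$ for stacks.
\item[(B2)] On the critical scheme of a function on a smooth variety $U$, we have $\nu=(-1)^{\dim U}(1-\chi(\text{Milnor fiber}))$. This is the Euler characteristic of the stalk of the perverse sheaf of vanishing cycles. At an isolated point it is the length of the critical scheme.
\item[(B3)] Let $L_1,L_2$ be smooth Lagrangian subvarieties of a quasi-projective symplectic variety, and let $T$ be a proper connected component of the scheme $L_1\cap L_2$. The contribution $(L_1\cdot L_2)_T$ of $T$ to the intersection number is $\int_T\nu\,d\chi$.
\end{enumerate}

\subsection{Hilbert schemes and character schemes}
\subsubsection{}
In this paragraph $\pi$ may be any finitely generated group. Let $X_n(\pi)$ be the affine quotient of $\Hom(\pi,GL_n)$ by $GL_n$ over $\ooo$. It is of finite type, and its geometric points are the semisimple representations. An $R$-point of $\Hilb_n(\pi)$ is a pair $(V,v)$, where $V$ is an $R[\pi]$-module, locally free of rank $n$ over $R$, and $v$ generates $V$ over $R[\pi]$. This scheme is the GIT quotient of $\Hom(\pi,GL_n)\times\mathbb{A}^n$ for the determinant character, so it is projective over $X_n(\pi)$ (see \cite{Rei} for the construction and \cite{Ses} for quotients over a base). If $\pi$ is free of rank $r$, it is smooth of dimension $(r-1)n^2+n$.

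Over a field, the tangent space at $(V,v)$ is $\Hom_\pi(I,V)$, where $I$ is the annihilator of $v$ in the group algebra. Hence
\begin{equation}\label{tangent}
\dim T_{(V,v)}\Hilb_n(\pi)=n+h^1(\pi,\End V)-h^0(\pi,\End V).
\end{equation}

Let $\bar\rho$ be isolated. Since $\ooo$ is henselian, the connected component of $\bar\rho$ in $X_n(\pi)$ is finite over $\ooo$ and has $\bar\rho$ as its only closed point. Its inverse image is $\Hilb_n(\pi)_{\bar\rho}$, which is therefore projective over $\ooo$.

\subsubsection{}
We return to the notation of \ref{setup}. The class $\gamma$ defines a $\ZZ/p$-grading of the group algebra of $\pi$, hence an action of $\mu_p$ on $\Hilb_n(\pi)$.

\begin{lemm}\label{fixed}
Induction identifies $\Hilb_{n/p}(\tpi)$ with the fixed scheme of $\mu_p$ in $\Hilb_n(\pi)$.
\end{lemm}
\begin{proof}
An $R$-point $(V,v)$ is fixed if and only if the annihilator of $v$ is homogeneous. This means that $V=\bigoplus_{j\in\ZZ/p}V_j$, with $v\in V_0$ and $gV_j=V_{j+\gamma(g)}$ for $g\in\pi$. Equivalently, $V$ is induced from the $\tpi$-module $V_0$ generated by $v$.
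\end{proof}

\subsection{Non-Haken manifolds}
The following application of trees is well known.

\begin{prop}\label{finite}
If $M$ is non-Haken, then $X_2(\pi)$ is finite over $\ooo$. Moreover $H_1(M,\ZZ)$ is finite, and so is $H_1(\tM,\ZZ)$ for every connected double cover $\tM$.
\end{prop}
\begin{proof}
Every action of $\pi$ on a tree has a fixed point, since otherwise $M$ would contain an essential surface \cite[\S2]{Sha}. In particular $H_1(M,\ZZ)$ is finite.

As $X_2(\pi)$ is affine and of finite type, it suffices to check the valuative criterion of properness. A point of $X_2(\pi)$ over a discretely valued field comes from a representation $\rho$ over a finite extension. The determinant of $\rho$ has finite order, and $\rho$ fixes a point of the Bruhat--Tits tree. So $\rho$ preserves a lattice, and all invariant functions take integral values at $\rho$.

Finally, induction is a map with finite fibers from $\Hom(\tpi,\CC^\times)$ to the finite set $X_2(\pi)(\CC)$.
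\end{proof}

\section{A localization theorem in mixed characteristic}\label{secloc}
\subsection{The statement}
Let $S$ be a smooth quasi-projective $\ooo$-scheme of dimension $2d$ with an action of $\mu_p$, and let $F$ be an invariant unit on $S$. For $i=1,2$, let $L_i\subseteq S$ be a smooth closed $\mu_p$-stable subscheme of dimension $d$, and let $y_i$ be a unit on $L_i$ with $y_i^p=F|_{L_i}$. Put
\[D=S^{\mu_p},\qquad Z=L_1\cap L_2,\]
and write $Y^D=Y\cap D$ for a subscheme $Y$ of $S$. The group scheme $\mu_p$ is linearly reductive, so $D$ and the $L_i^D$ are smooth over $\ooo$. We assume the following.
\begin{enumerate}
\item[(H1)] The critical scheme of $F$ on $S_k$ is $D_k$.
\item[(H2)] We have $F|_D=u^p$ for a unit $u$ on $D$.
\item[(H3)] The components of $D$ have even dimension, and $L_i^D$ has everywhere half the dimension of $D$.
\item[(H4)] The scheme $Z$ is proper over $\ooo$.
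\end{enumerate}
For $x\in Z^D(k)$, put
\[w(x)=\dim T_xZ_k-\dim T_xZ^D_k.\]
For a connected component $T$ of $Z^D_\Kb$, let $w(T)=w(x)$, where $x$ is any specialization of a point of $T$. The proof will show that its parity is well defined.

\begin{theorem}\label{loc}
Under these hypotheses,
\[\sum_{T\in\pi_0(Z_\Kb)}\frac{y_2}{y_1}(T)\,(L_1\cdot L_2)_T=\sum_{T\in\pi_0(Z^D_\Kb)}(-1)^{w(T)}\,\frac{y_2}{y_1}(T)\,(L_1^D\cdot L_2^D)_T ,\]
where the intersection numbers are taken in $S_\Kb$ on the left and in $D_\Kb$ on the right.
\end{theorem}

\subsubsection{Outline of the proof}
The left-hand side is a cup product with coefficients in the Kummer sheaf of $F$. We show that the nearby cycles of this sheaf form a rank one local system on $D_k$. This gives the formula up to a locally constant factor. We determine the factor by applying the same formula to transversal germs.

\subsection{Nearby cycles of the Kummer sheaf}
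Let $\Lambda=\bar{\QQ}_\ell$ with $\ell\neq p$. We identify the subring $\ZZ[\zeta_p]$ of $K$ with a subring of $\Lambda$, and we omit Tate twists. Let
\[Y=\{t^p=F\}\subseteq S\times\Gm.\]
The generic fiber of $Y\to S$ is a $\mu$-torsor. Let $\LL^+$ be the associated rank one local system and $\LL^-$ its dual. We write $2r$ for the codimension of $D$ and $2e=2d-2r$ for its dimension. Both are locally constant on $D$.

\begin{lemm}\label{morse}
Let $x\in D(k)$. On an \'etale neighborhood of $x$, there are an extension of $u$ and \'etale coordinates $(\xi_1,\eta_1,\dots,\xi_r,\eta_r,z_1,\dots,z_{2e})$ vanishing at $x$, such that
\[D=\{\xi=\eta=0\},\qquad F=u^p(1+q),\qquad q=\sum_{i=1}^r\xi_i\eta_i .\]
\end{lemm}
\begin{proof}
On a stable affine neighborhood of $x$, extend $u$ to an invariant function. Let $I$ be the ideal of $D$. The function $F-u^p$ is an invariant element of $I$. Since $I/I^2$ has no invariants, it lies in $I^2$. Choose local generators $f_1,\dots,f_{2r}$ of $I$ and write
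\[F/u^p-1=\sum_{i\leq j}a_{ij}f_if_j.\]
We regard the right-hand side as a quadratic form with coefficients in the local ring of $S$. By (H1), the partial derivatives of $F$ generate the ideal of $D_k$, and $d(u^p)=0$ on $S_k$. So the polar form is non-degenerate at $x$. Over a strictly henselian ring, a quadratic form of even rank with non-degenerate polar form is hyperbolic, also in residue characteristic $2$. A linear change of the generators $f_i$ therefore gives the $\xi_i,\eta_i$. For the $z_j$ we lift coordinates of $D$.
\end{proof}

The next computation is a variant of the classical one for ordinary quadratic singularities \cite[XV]{SGA7}.

\begin{prop}\label{nearby}
Let $\iota:D_k\to S_k$ be the inclusion. Then $R\Psi\LL^{\pm}=\iota_*\EE^\pm[-2r]$, where $\EE^\pm$ are local systems of rank one on $D_k$.
\end{prop}
\begin{proof}
Over $S_k-D_k$ we have $d(t^p-F)=-dF\neq0$. So $Y$ is smooth over $\ooo$ there, and its nearby cycles are constant. The finite map $Y_k\to S_k$ is a universal homeomorphism, and $\mu$ acts trivially on $Y_k$. Hence $R\Psi\LL^\pm=0$ outside $D_k$.

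By Lemma \ref{morse} and smooth base change, it remains to compute the stalk at the origin when $F=1+q$ on an open subset of $\mathbb{A}^{2r}$. The case $r=0$ is trivial. Let $B=\mathrm{Spec}\,\ooo[a,(1+a)^{-1}]$ and let $\mathcal{K}$ be the Kummer sheaf of $1+a$ whose inverse image by $q$ is $\LL^\pm$. By the first paragraph, $R\Psi\mathcal{K}=0$. We compactify $q$ to the family of quadrics
\[h:\{q(\xi,\eta)=a\,x_0^2\}\subseteq\PP^{2r}\times B\longrightarrow B .\]
The map $h$ is smooth outside the section $\xi=\eta=a=0$. So $R\Psi(h^*\mathcal{K})$ is supported at the origin. By proper base change, its stalk there is the stalk of $R\Psi(\mathcal{K}\otimes Rh_*\Lambda)$ at $a=0$.

For $a\neq0$, the fiber of $h$ is a smooth quadric of dimension $2r-1$, whose cohomology is spanned by the powers of the hyperplane class. For $a=0$ it is the cone over a smooth quadric of dimension $2r-2$, and it has one more class, in degree $2r$. So the cone of $\bigoplus_{j=0}^{2r-1}\Lambda[-2j]\to Rh_*\Lambda$ is $\Lambda[-2r]$, supported on $a=0$. The constant terms contribute nothing because $R\Psi\mathcal{K}=0$. The stalk is therefore $\Lambda[-2r]$.
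\end{proof}

\subsection{Proof of Theorem \ref{loc}}
\subsubsection{Specialization}
For a closed subscheme $C\subseteq S$ and a sheaf $\mathcal{G}$ on $S_\Kb$, there is a specialization map
\[H^*_C(S_\Kb,\mathcal{G})\longrightarrow H^*_C(S_k,R\Psi\mathcal{G}).\]
It is the restriction to $S_k$ of cohomology with supports of the direct image of $\mathcal{G}$ on $S\otimes\bar{\ooo}$. It commutes with cup products, with \'etale restriction and with enlargement of $C$.

Suppose that $C$ is proper and $\mathcal{G}=\Lambda$. Then specialization preserves the degree map on $H^{4d}_C$. Indeed, the source is spanned by classes of points of $C_\Kb$, and each point extends to a section of $C$ after a finite extension of $\ooo$.

\subsubsection{The formula up to a factor}
Let $L\subseteq S$ be smooth and closed of dimension $d$, with $L^D$ smooth of dimension $e$. Let $y$ be a $p$-th root of $F$ on $L$. It trivializes $\LL^\pm$ on $L_\Kb$, so the Gysin map gives classes
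\[[L,y]^\pm\in H^{2d}_L(S_\Kb,\LL^\pm),\qquad [L,\zeta y]^\pm=\zeta^{\pm1}[L,y]^\pm\quad(\zeta\in\mu).\]
The left-hand side of Theorem \ref{loc} is the degree of $[L_1,y_1]^-\cup[L_2,y_2]^+$.

By Proposition \ref{nearby} and purity,
\[H^{2d}_L(S_k,R\Psi\LL^\pm)=H^{2e}_{L^D}(D_k,\EE^\pm)=H^0(L^D_k,\EE^\pm).\]
Let $s^\pm(L,y)$ be the section obtained by specializing $[L,y]^\pm$. Since $\iota^!\Lambda=\Lambda[-4r]$, the product $R\Psi\LL^-\otimes R\Psi\LL^+\to\Lambda$ is the composite of a morphism $\langle\,,\rangle:\EE^-\otimes\EE^+\to\Lambda$ and the Gysin map of $\iota$. Using (H4), we obtain
\begin{equation}\label{factor}
\sum_{T\in\pi_0(Z_\Kb)}\frac{y_2}{y_1}(T)\,(L_1\cdot L_2)_T=\sum_{T\in\pi_0(Z^D_k)}\langle s^-(L_1,y_1),s^+(L_2,y_2)\rangle|_T\;(L^D_{1,k}\cdot L^D_{2,k})_T .
\end{equation}
The derivation does not require the $L_i$ to be stable under $\mu_p$. It also applies on any affine \'etale neighborhood of a point of $D_k$.

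\subsubsection{The value of the factor}
Fix $x\in D(k)$ and coordinates as in Lemma \ref{morse}. By a germ we mean a pair $(L,y)$ as above on an \'etale neighborhood of $x$, such that $x\in L$ and $y=u$ on $L^D$. We write $s^\pm(L)\in\EE^\pm_x$ for the value of its section at $x$. Let $W(L)$ be the image of $T_xL_k$ in $N=T_xS_k/T_xD_k$. It has dimension $r$.

The subspace $W(L)$ is isotropic for the quadratic form $q$ on $N$. To see this, let $J$ be the ideal of $L^D$ in $L$. We have $y-u\in J$ and $y^p-u^p\in J^2$, so $p(y-u)\in J^2$. Since $J/J^2$ is flat over $\ooo$, we get $y-u\in J^2$. On $L_k$ this gives $u^pq=(y-u)^p\in J^{2p}$, so the quadratic term of $q$ vanishes.

Conversely, let $W\subseteq N$ be maximal isotropic and let $W_0\subseteq T_xD_k$ have dimension $e$. Lift $W$ to an isotropic direct summand of $\ooo^{2r}$ and $W_0$ to a direct summand of $\ooo^{2e}$. In our coordinates their sum, with $y=u$, is a germ with tangent space $W\oplus W_0$.

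\begin{lemm}\label{sign}
For any two germs, $\langle s^-(L),s^+(L')\rangle=(-1)^{\dim (W(L)\cap W(L'))}$.
\end{lemm}
\begin{proof}
Suppose first that $L_k$ and $L'_k$ are transversal at $x$. Then $L^D_k$ and $L'^D_k$ are transversal in $D_k$. Both intersections are \'etale over $\ooo$ at $x$. After shrinking, $L\cap L'$ is a single section, contained in $D$, on which $y=y'=u$. Formula \eqref{factor} gives $\langle s^-(L),s^+(L')\rangle=1$.

For $r>0$, the maximal isotropic subspaces of $N$ form two irreducible families. The parity of $\dim (W\cap W')$, for fixed $W$, is constant on each family and distinguishes them. Two subspaces of one family have a common isotropic complement. Hence two germs $L',L''$ with $W(L'),W(L'')$ in the same family are both transversal to some germ $L$. Then $s^+(L')$ and $s^+(L'')$ both pair to $1$ with $s^-(L)$. They are equal, because $\EE_x^+$ is a line. For $r=0$ the same argument applies to any two germs and proves the lemma.

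It remains to show that the two families give opposite values of $s^+$. Put
\[C=\{\xi_1=\dots=\xi_{r-1}=z_1=\dots=z_e=0\},\qquad L'=C\cap\{\xi_r=0\},\qquad L''=C\cap\{\eta_r=0\}.\]
With $y=u$, these two germs belong to different families. Over $C$, the scheme $Y$ has equation $(t/u)^p=1+\xi_r\eta_r$. On its smooth generic fiber, the divisor of $t/u-1$ is the sum of the graphs of $u$ over $L'$ and $L''$. A principal divisor has zero cohomology class, so
\[[L',u]^++[L'',u]^+=0\quad\text{in }H^{2d}_C(S_\Kb,\LL^+).\]
But $C^D=L'^D=L''^D$ and $R\Psi\LL^+$ is supported on $D_k$. Enlarging the support from $L'$ or $L''$ to $C$ is thus an isomorphism on the special fiber. We conclude that $s^+(L')+s^+(L'')=0$.
\end{proof}

\subsubsection{End of the proof}
On the smooth scheme $L_i^D$ we have $y_i=\zeta_iu$ with $\zeta_i\in\mu$ locally constant. At $x\in Z^D(k)$, the pairs $(L_i,y_i/\zeta_i)$ are germs. The action of $\mu_p$ splits all tangent spaces at $x$ into fixed and moving parts, so $\dim(W(L_1)\cap W(L_2))=w(x)$. By Lemma \ref{sign}, the factor in \eqref{factor} equals $(-1)^{w(x)}\zeta_2/\zeta_1$.

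Since $Z^D$ is proper and $\ooo$ is henselian, the components of $Z^D_k$ correspond to those of $Z^D$. Each component contributes equally to $L_1^D\cdot L_2^D$ in the special and the generic fiber, by specialization with constant coefficients. On its generic fiber, $\zeta_2/\zeta_1=y_2/y_1$. This proves Theorem \ref{loc}. \qed

\section{Transfer to a cyclic cover}\label{sectransfer}
\subsection{The scheme attached to a Heegaard splitting}
\subsubsection{}
Let $M=U_1\cup_\Sigma U_2$ be a Heegaard splitting of genus $g\geq2$, and let $\Sigma^\circ$ be the complement of a disc in $\Sigma$. Choose standard generators $a_i,b_i$ of $\pi_1(\Sigma^\circ)$ such that the $b_i$ are meridians of $U_1$. The boundary is $\partial=\prod_i[a_i,b_i]$. Homeomorphisms of $U_1$ induce all automorphisms of $H_1(U_1,\ZZ)$, so we may assume that $\gamma(a_1)=1$ and that $\gamma$ vanishes on the other generators.

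Let $S$ be the $\ooo$-scheme of triples $(V,v,w)$, where $(V,v)$ is a point of $\Hilb_n(\pi_1\Sigma^\circ)$, with representation $\rho$, and $w\in V^*$ satisfies
\begin{equation}\label{moment}
\rho(\partial)=1+vw .
\end{equation}
The group $\mu_p$ acts on $S$ by rescaling $\rho(a_1)$. As in Lemma \ref{fixed}, a point of the fixed scheme $D$ is a triple with a grading $V=\bigoplus V_j$, where in addition $w$ vanishes on $V_j$ for $j\neq0$. We put
\[F=\det\rho(b_1),\qquad d=(g-1)n^2+n .\]

\begin{prop}\label{hyp}
The scheme $S$ is smooth of dimension $2d$, and it satisfies (H1) and (H2).
\end{prop}
\begin{proof}
Consider an $R$-point of $S$ with a basis of $V$, and write $A_i=\rho(a_i)$, $B_i=\rho(b_i)$. For $s\in\{0,1\}$, we determine the matrices $X$ such that
\begin{equation}\label{lagrange}
\Tr\big(X\,\delta(\rho(\partial)-vw)\big)=s\,\delta\log F
\end{equation}
for all first order variations of $A_i,B_i,v,w$. We claim that \eqref{lagrange} is equivalent to
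\begin{equation}\label{solution}
Xv=0,\qquad wX=0,\qquad B_i^{-1}XB_i=X,\qquad A_i^{-1}XA_i=X+s\,\delta_{i1}.
\end{equation}
The variations of $w$ and $v$ give the first two conditions. They imply $\rho(\partial)X=X$. Let $z=(\delta\rho)\rho^{-1}$ be the cocycle of the variation. The remaining condition is $\Tr(Xz(\partial))=s\,\Tr\, z(b_1)$. With $P_i=\prod_{j\leq i}[A_j,B_j]$, we have
\[z(\partial)=\sum_i\Ad(P_{i-1})\Big(\big(1-\Ad(A_iB_iA_i^{-1})\big)z(a_i)+\big(\Ad(A_i)-\Ad([A_i,B_i])\big)z(b_i)\Big).\]
Put $X_i=P_i^{-1}XP_i$. The coefficient of $z(a_i)$ says that $X_{i-1}$ commutes with $A_iB_iA_i^{-1}$, and then $X_i=B_iX_{i-1}B_i^{-1}$. The coefficient of $z(b_i)$ says that $A_i^{-1}X_{i-1}A_i=X_i+s\,\delta_{i1}$. The left-hand side commutes with $B_i$, hence so does $X_i$, and $X_i=X_{i-1}$. This gives \eqref{solution}. The converse follows from the same formula.

For $s=0$, the matrix $X$ commutes with $\rho$ and kills the cyclic vector, so $X=0$. Thus the equation \eqref{moment} has surjective differential, and $S$ is smooth of dimension $(2g-1)n^2+2n-n^2=2d$.

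Let $R$ be a $k$-algebra. An $R$-point is critical for $F$ if and only if \eqref{solution} has a solution with $s=1$. In that case $X^p-X$ commutes with $\rho$ and kills $v$, so it is zero. The eigenspaces $V_j=\ker(X-j)$ then show that the point lies in $D$. Conversely, on $D$ the operator equal to $j$ on $V_j$ is a solution. This proves (H1).

On $D$, the operator $\rho(\partial)$ is the identity on $V_j$ for $j\neq 0$, and its determinant on $V$ is $1$. So its determinant on every $V_j$ is $1$. All generators except $a_1$ preserve $V_j$, so this determinant equals $\det(B_1|V_{j-1})/\det(B_1|V_j)$. Hence $F=\det(B_1|V_0)^p$ on $D$, which is (H2).
\end{proof}

\subsubsection{The two Lagrangians}
Let $L_i=\Hilb_n(\pi_1U_i)$, embedded in $S$ with $w=0$. It is smooth, closed and $\mu_p$-stable, of dimension $d$. By van Kampen's theorem and Lemma \ref{fixed}, we have equalities of schemes
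\[L_1\cap L_2=\Hilb_n(\pi),\qquad L_1^D\cap L_2^D=\Hilb_{n/p}(\tpi).\]

The complex variety $S_\CC$ is a multiplicative quiver variety, and it is symplectic \cite{VdB}, \cite{Yam}. Its form is obtained by quasi-Hamiltonian reduction from the fusion of $\Hom(\pi_1\Sigma^\circ,GL_n)$ with the space of pairs $(v,w)$. The $2$-form on the first factor is invariant under mapping classes and under twisting by characters, and it vanishes on $\{B_1=\dots=B_g=1\}$ \cite[\S9]{AMM}. So it vanishes on the representations of either handlebody. The $2$-form on the second factor vanishes on $w=0$. The fusion term vanishes on $L_i$ because both moment maps are constant there. Hence the $L_{i,\CC}$ are Lagrangian.

The finite group $\mu$ preserves the symplectic form. Therefore $D_\CC$ is symplectic and the $L^D_{i,\CC}$ are Lagrangian in it. As all these schemes are smooth over $\ooo$, (H3) follows.

\subsubsection{The roots of $F$}
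On $L_1$ we have $F=1$, and we take $y_1=1$. Let $a_1^*\in H^1(U_1,\ZZ)$ be the class dual to $a_1$. Its coboundary in $H^2(M,U_1;\ZZ)\cong H_1(U_2,\ZZ)$ is $\pm[b_1]$. Modulo $p$, the class $a_1^*$ extends to $\gamma$. So $[b_1]=pc'$ in the free group $H_1(U_2,\ZZ)$, and by the definition of the Bockstein, $c'$ maps to $\pm c_\gamma$. We take $y_2=\det\rho(c')$. On $\Hilb_n(\pi)$ we then have
\begin{equation}\label{weight}
y_2/y_1=\det\rho(c_\gamma)^{\pm1}.
\end{equation}

\subsection{Proof of Theorem \ref{transfer}}
Since $\mu_p$ is connected, $\Hilb_n(\pi)_{\bar\rho}$ and its complement in $\Hilb_n(\pi)$ are $\mu_p$-stable. We remove this complement from $S$. Then $Z=\Hilb_n(\pi)_{\bar\rho}$ and (H4) holds. If $p\nmid n$, then $D$ is empty, and the theorem follows from Theorem \ref{loc} and (B3). Suppose that $p\mid n$. We claim that on each component $T$ of $Z^D_\Kb$,
\begin{equation}\label{signs}
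(-1)^{w(T)}\det\rho(c_\gamma)=(-1)^{n-n/p}.
\end{equation}
Granting this, the theorem follows from Theorem \ref{loc} by applying (B3) on both sides. The exponent in \eqref{weight} is immaterial: changing it conjugates the left-hand side, while the right-hand side is an integer.

The transfer of $c_\gamma$ to $\tM$ is Poincar\'e dual to the Bockstein of $\gamma|_{\tM}=0$, so it vanishes. By the formula for the determinant of an induced representation, $\det\rho(c_\gamma)$ on $Z^D_\Kb$ is the $(n/p)$-th power of the sign of $c_\gamma$ acting on $\pi/\tpi$. This sign is $1$ if $p$ is odd. If $p=2$ it is $(-1)^{\gamma^3}$, where $\gamma^3=\langle\gamma\cup\gamma\cup\gamma,[M]\rangle=\gamma(c_\gamma)$.

Let $x=(V,v)\in Z^D(k)$. Consider the local systems $E_j=\Hom(V_0,V_j)$ on $\tM$. By \eqref{tangent} and Shapiro's lemma,
\[w(x)=n-n/p+\sum_{j\neq0}\big(h^1(\tM,E_j)-h^0(\tM,E_j)\big).\]
By Poincar\'e duality and the vanishing of the Euler characteristic, $h^1-h^0$ takes the same value on a local system and on its dual. The dual of $E_j$ is a translate of $E_{-j}$ by a deck transformation. If $p$ is odd, the sum is therefore even, and \eqref{signs} holds.

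If $p=2$, let $\tau$ be the deck transformation. The trace of the composition is a perfect pairing between $E_1$ and $\tau^*E_1=\Hom(V_1,V_0)$, symmetric under $\tau$. By Proposition \ref{parity},
\[w(x)\equiv n/2+(n/2)^2\gamma^3\pmod 2.\]
This gives \eqref{signs} again. \qed

\subsection{Proof of Corollary \ref{carayol}}
The lifts of $\bar\rho$ are irreducible. Over each of them, $\Hilb_n(\pi)_\CC$ is a $\PP^{n-1}$-bundle over a fat point of $X_n(\pi)_\CC$. This point is a critical scheme, being an intersection of two Lagrangians in the character variety of $\Sigma$. By (B1) and (B2), the left-hand side of Theorem \ref{transfer} is $(-1)^{n-1}n\sum m(\rho)\det\rho(c_\gamma)$.

If $\bar\rho$ is not induced, the right-hand side is zero. If $\bar\rho=\Ind\,\bar\sigma$, the $p$ conjugates of $\bar\sigma$ are irreducible and distinct, and they contribute equally. The right-hand side is then
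\[(-1)^{n-n/p}\cdot p\cdot(-1)^{n/p-1}\frac np\sum m(\sigma)=(-1)^{n-1}n\sum m(\sigma).\]
This proves the corollary. \qed

\section{Duality between $SL_2$ and $PGL_2$}\label{secdual}
In this section, $M$ is non-Haken and $n=p=2$. All schemes are over $\CC$.

\subsection{Local contributions}
\subsubsection{Notation}
Let $\Xi=\Hom(\pi,\CC^\times)$, a finite group of order $h$. Let $\Gamma=H^1(M,\ZZ/2)$, viewed as the $2$-torsion of $\Xi$. The letter $\rho$ runs over the finite set of semisimple representations $\pi\to GL_2(\CC)$. The group $\Xi$ acts on this set by twisting, with stabilizers $\Gamma_\rho\subseteq\Gamma$.

Since $H_2(M,\ZZ)=0$, we have $H^2(\pi,\CC^\times)=0$. So the closed points of $\Loc_{PGL_2}(M)$ are the $\Xi$-orbits. The closed points of $\Loc_{SL_2}(M)$ are the $\rho$ with $\det\rho=1$. Each connected component of these stacks contains one closed point.

\subsubsection{Charts}
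Let $H$ be the centralizer in $PGL_2$ of the projectivization of $\rho$, so that $H/H^0=\Gamma_\rho$. Let $V_\rho=H^1(M,\ad\rho)$, where $\ad\rho$ denotes $\mathfrak{sl}_2$. By Luna's slice theorem, the component of $\rho$ in $\Loc_{PGL_2}(M)$ is $[R/H]$. Here $R\subseteq V_\rho$ is an invariant closed subscheme, and every orbit in $R$ has $0$ in its closure. Moreover $R$ is a component of the critical scheme of an invariant polynomial $f$. This is the existence of equivariant critical charts \cite[\S2.6]{Joy}. In our case $H$ is finite or a torus, unless $V_\rho=0$.

By the construction of \cite{BBBJ}, on this component
\begin{equation}\label{chart}
\varphi=\varphi_f\big(\QQ[\dim V_\rho-\dim H]\big)\otimes\epsilon .
\end{equation}
The rank one local system $\epsilon$ compares the orientation with the canonical bundle of $[V_\rho/H]$. Since the orientation is a trivial line bundle, $H$ acts on the stalk of $\epsilon$ at $0$ by the character $\det V_\rho\otimes\det\mathrm{Lie}(H)$, which has order at most $2$.

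The maps from $\Hom(\pi,GL_2)$ and $\Hom(\pi,SL_2)$ to $\Hom(\pi,PGL_2)$ are \'etale. The component of $\rho$ in $[\Hom(\pi,GL_2)/PGL_2]$ is $[R/H^0]$. If $\det\rho=1$, its component in $\Loc_{SL_2}(M)$ is a $\mu_2$-gerbe over $[R/H^0]$. We put
\[\HH_\rho=H^*([R/H^0],\varphi),\qquad\Omega(\rho)=\dim\HH^0_\rho .\]
Then
\begin{equation}\label{sums}
H^*(\Loc_{SL_2}(M),\varphi)=\bigoplus_{\det\rho=1}\HH_\rho,\qquad H^*(\Loc_{PGL_2}(M),\varphi)=\bigoplus_{\rho\bmod\Xi}\HH_\rho^{\Gamma_\rho}.
\end{equation}
Let $I(\rho)$ be the integral of $\nu$ over the part of $\Hilb_2(\pi)$ above $\rho$. This part is open in a $\PP^1$-bundle over $[R/H^0]$.

\begin{prop}\label{local}
The contributions are as follows.
\begin{enumerate}
\item If $\rho$ is scalar, then $\Gamma_\rho=1$, $\HH_\rho=A[-3]$ and $I(\rho)=0$.
\item If $\rho=\chi\oplus\chi'$ with $\chi\neq\chi'$, then $\HH_\rho=\HH^0_\rho\oplus H^*(B\Gm)[-1]$ and $I(\rho)=1-2\Omega(\rho)$. If $\chi/\chi'$ has order $2$, then $\HH^0_\rho=0$ and $\HH_\rho^{\Gamma_\rho}=A[-3]$. Otherwise $\Gamma_\rho=1$.
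\item If $\rho$ is irreducible, then $\HH_\rho=\HH^0_\rho$ and $I(\rho)=-2\Omega(\rho)$. Every non-trivial element of $\Gamma_\rho$ has trace $1$ on $\HH_\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{finite}, $H^1(M,\CC_\gamma)=0$ for all $\gamma\in\Gamma$.

(1) Here $V_\rho=0$ and the component is $BPGL_2$. A scalar representation has no cyclic vector.

(2) Here $H^0=\Gm$ acts on $V_\rho=V^+\oplus V^-$ with weights $\pm1$, where $V^\pm=H^1(M,(\chi/\chi')^{\pm1})$. By Poincar\'e duality, both summands have the same dimension $m$. The set $R$ is the union of the two cones $R\cap V^\pm$. It is contractible, so $\epsilon$ is trivial on $[R/\Gm]$.

Let $Q$ be the affine quotient of $V_\rho$, and consider the maps
\[\alpha:[V_\rho/\Gm]\to Q,\qquad\alpha^+:(V_\rho-V^-)/\Gm\to Q.\]
For $m>0$, the map $\alpha^+$ is a small resolution with central fiber $\PP(V^+)$. So $P=\alpha^+_*\QQ[2m-1]$ is the intersection complex of $Q$. For $m=0$ we put $P=0$. The Gysin triangle of $V^-$ reads
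\[H^*(B\Gm)[-1]\otimes\QQ_0\longrightarrow\alpha_*\QQ[2m-1]\longrightarrow P\overset{+1}{\longrightarrow}.\]
It splits, since $\PP(V^+)$ and $B\Gm$ have only even cohomology. Vanishing cycles commute with $\alpha_*$ by \cite[\S4.1]{DM}, applied to the quiver with two vertices and $m$ arrows in each direction. Hence
\[\HH_\rho=(\varphi_fP)_0\oplus H^*(B\Gm)[-1].\]
Near $0$, the perverse sheaf $\varphi_fP$ is supported at $0$. So the first summand lies in degree $0$. The decomposition is $A$-linear, by parity and because the Gysin map is $A$-linear.

We turn to $I(\rho)$. The split representation gives one point of $\Hilb_2(\pi)$. The circle acts freely on the Milnor fiber of $f$ at $0$, so $\nu=1$ at this point by (B1) and (B2). The other points of $R$ are non-split extensions, and the cyclic vectors of such an extension, up to scalars, form an affine line. By (B1), (B2) and proper base change, the points above $\PP(V^+)$ contribute $-\chi((\varphi_fP)_0)=-\Omega(\rho)$. By symmetry, so do those above $\PP(V^-)$.

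If $\chi/\chi'$ has order $2$, then $m=0$ and $H=O(2)$. The non-trivial component of $H$ acts by $-1$ on $\epsilon$ and on $H^2(B\Gm)$. The invariants form a free $A$-module with one generator in degree $3$.

(3) Here $H$ is finite and $f$ has an isolated critical point. So $\HH_\rho$ lies in degree $0$ and has dimension $\nu_R(0)$. The scheme $\Hilb_2(\pi)$ is a $\PP^1$-bundle over $R$, which gives $I(\rho)$.

Let $\gamma\in\Gamma_\rho$ be non-trivial. It is represented by a matrix $t$ of trace zero with $t\rho t^{-1}=\rho\otimes\gamma$. The fixed space of the involution $\Ad(t)$ on $\ad\rho$ is the line $\CC t\cong\CC_\gamma$. Hence $t$ acts by $-1$ on $V_\rho$. Let $m=\dim V_\rho$. If $m=0$, the claim is clear. Otherwise $t$ acts freely on the Milnor fiber, so its Lefschetz number there is zero. The reduced cohomology of the Milnor fiber lies in degree $m-1$, so the trace of $t$ on it is $(-1)^m$. The action on $\epsilon$ contributes another factor $(-1)^m$.
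\end{proof}

\subsection{The weighted count}
\begin{prop}\label{count}
For every non-zero $\gamma\in\Gamma$,
\[\sum_\rho\Omega(\rho)\det\rho(c_\gamma)=\sum_{\rho:\ \gamma\in\Gamma_\rho}\Tr(\gamma\,|\,\HH^0_\rho).\]
Both sides equal $\frac12|H_1(\tM,\ZZ)|-\frac14h$.
\end{prop}
\begin{proof}
By Proposition \ref{finite}, every $\bar\rho$ is isolated, and the schemes $\Hilb_2(\pi)_{\bar\rho}$ cover $\Hilb_2(\pi)$. The complex scheme $\Hilb_1(\tpi)$ consists of $|H_1(\tM,\ZZ)|$ reduced points. We sum Theorem \ref{transfer} over all $\bar\rho$ and use Proposition \ref{local}:
\[\sum_{\{\chi,\chi'\},\ \chi\neq\chi'}\chi(c_\gamma)\chi'(c_\gamma)-2\sum_\rho\Omega(\rho)\det\rho(c_\gamma)=-|H_1(\tM,\ZZ)|.\]
Since $H^1(M,\ZZ)=0$, the class $c_\gamma$ has order exactly $2$. So $\sum_\chi\chi(c_\gamma)=0$, and the first sum is $-h/2$. This gives the value of the left-hand side of the proposition.

By Proposition \ref{local}, the right-hand side is the number of irreducible $\rho$ with $\rho\otimes\gamma\cong\rho$. These are the representations induced from the characters of $\tpi$ that do not extend to $\pi$, each arising twice. Exactly $h/2$ characters of $\tpi$ extend to $\pi$, so we find the same value.
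\end{proof}

\subsection{Proof of Theorem \ref{main}}
By \eqref{sums} and Proposition \ref{local}, each of the two modules is the direct sum of its degree $0$ part and its odd part.

The odd part comes from the reducible closed points. For both groups these are indexed by the characters $\chi\in\Xi$ up to inversion, through $\mathrm{diag}(\chi,\chi^{-1})$ for $SL_2$ and $\mathrm{diag}(\chi,1)$ for $PGL_2$. In both cases the contribution is $A[-3]$ if $\chi^2=1$, and $H^*(B\Gm)[-1]$ otherwise. So the odd parts are isomorphic.

It remains to compare the dimensions in degree $0$. The first equality of Proposition \ref{count} is trivially true for $\gamma=0$. We sum it over all $\gamma\in\Gamma$.

The map $\gamma\mapsto c_\gamma$ is an isomorphism from $\Gamma$ onto the $2$-torsion of $H_1(M,\ZZ)$. Hence $\sum_\gamma\det\rho(c_\gamma)$ equals $|\Gamma|$ if $\det\rho$ is a square in $\Xi$, and $0$ otherwise. There are $h/|\Gamma|$ squares, and twisting preserves $\Omega$. The sum of the left-hand sides is therefore
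\[h\sum_{\det\rho=1}\Omega(\rho)=h\dim H^0(\Loc_{SL_2}(M),\varphi).\]
The orbit of $\rho$ has $h/|\Gamma_\rho|$ elements. The sum of the right-hand sides is therefore
\[\sum_\rho|\Gamma_\rho|\dim(\HH^0_\rho)^{\Gamma_\rho}=h\dim H^0(\Loc_{PGL_2}(M),\varphi).\]
This completes the proof. \qed

\subsection{Proof of Corollary \ref{skein}}
By \cite[Theorem A]{GS}, the dimension of the completed generic $G$-skein module is that of the renormalized cohomology of $\varphi$ in degree $0$. This cohomology is computed from the ordinary direct image of $\varphi$ on $BG$. The finite gerbe $BSL_2\to BPGL_2$ identifies the constructible derived categories of the two stacks, compatibly with their cohomology functors. Both categories are equivalent to that of perfect dg modules over $A$ \cite[\S12]{BL}. Since $A$ is a polynomial ring in one variable, such a module is determined by its cohomology. So the two direct images are isomorphic by Theorem \ref{main}, which proves (1).

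Under the hypothesis of (2), all $V_\rho$ vanish. Each irreducible closed point then contributes a line to $H^0(\Loc_G(M),\varphi)$, and the other closed points contribute nothing. \qed

\appendix
\section{Semi-characteristics of double covers}\label{A}
Let $\tM\to M$ be the double cover attached to $\gamma\in H^1(M,\ZZ/2)$, with deck transformation $\tau$. Let $k$ be a field of characteristic $2$. Let $E$ be a $k$-local system on $\tM$ with a perfect pairing $E\otimes\tau^*E\to k$. We assume that the pairing is symmetric under $\tau$: its values on $E_x\otimes E_{\tau x}$ and on $E_{\tau x}\otimes E_x$ correspond under the exchange of the factors.

\begin{aprop}\label{parity}
We have $h^0(\tM,E)+h^1(\tM,E)\equiv\mathrm{rk}(E)\,\gamma^3\pmod 2$.
\end{aprop}
\begin{proof}
Choose a real function on $\tM$ that is odd under $\tau$ and has $0$ as a regular value. Its zero set $N$ cuts $\tM$ into two pieces $U$ and $U'=\tau U$. The surface $N/\tau$ is dual to $\gamma$. Since $M$ is orientable, $w_1(N/\tau)$ is the restriction of $\gamma$. Hence
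\[\chi(U)=\tfrac12\chi(N)=\chi(N/\tau)\equiv\gamma^3\pmod2 .\]
In what follows, cohomology has coefficients in $E$ unless stated otherwise, and congruences are modulo $2$.

By Poincar\'e duality, $b(\alpha,\alpha')=\int_N\alpha\cup\tau^*\alpha'$ is a non-degenerate form on $H^1(N)$. We claim that it is alternating. In characteristic $2$, Steenrod's external square lifts $\alpha\times\alpha$ to a class on $N\times N$, with coefficients in $E\boxtimes E$, that is equivariant for the exchange of the factors. Pull it back by $x\mapsto(x,\tau x)$ and apply the symmetric pairing. This shows that $\alpha\cup\tau^*\alpha$ comes from $H^2(N/\tau,k)$. Its integral is then divisible by $2$, so it is zero.

Let $W,W'\subseteq H^1(N)$ be the images of $H^1(U)$ and $H^1(U')$. Then $\tau^*W'$ is the image of $H^1(U,E^*)$, so $W'=W^\perp$ by Lefschetz duality. Since $b$ is alternating, $h^1(N)$ is even and $\dim(W\cap W')\equiv\dim W$. Therefore $\dim(W+W')\equiv\dim W$.

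Put $u_i=h^i(U)$ and $u_i'=h^i(U')$. The Mayer--Vietoris sequence, truncated at $W+W'$, gives
\[h^0(\tM)+h^1(\tM)\equiv u_0+u_0'+h^0(N)+u_1+u_1'+\dim W .\]
By duality, $h^i(U,N)=u'_{3-i}$ and $h^2(N)=h^0(N)$. The exact sequence
\[0\to W\to H^1(N)\to H^2(U,N)\to H^2(U)\to H^2(N)\to H^3(U,N)\to H^3(U)\to0\]
then gives $\dim W+u_1'+u_2+h^0(N)+u_0'+u_3\equiv0$. Adding the two congruences, we obtain
\[h^0(\tM)+h^1(\tM)\equiv u_0+u_1+u_2+u_3\equiv\mathrm{rk}(E)\,\chi(U).\qedhere\]
\end{proof}

\begin{thebibliography}{BDIKP}
\bibitem[AM]{AM} M. Abouzaid, C. Manolescu, \emph{A sheaf-theoretic model for $SL(2,\CC)$ Floer homology}, J. Eur. Math. Soc. 22 (2020).
\bibitem[AMM]{AMM} A. Alekseev, A. Malkin, E. Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. 48 (1998).
\bibitem[Beh]{Beh} K. Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009).
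\bibitem[BF]{BF} K. Behrend, B. Fantechi, \emph{Symmetric obstruction theories and Hilbert schemes of points on threefolds}, Algebra Number Theory 2 (2008).
\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015).
\bibitem[BL]{BL} J. Bernstein, V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.
\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, T. P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.
\bibitem[Car]{Car} H. Carayol, \emph{Sur les repr\'esentations galoisiennes modulo $\ell$ attach\'ees aux formes modulaires}, Duke Math. J. 59 (1989).
\bibitem[Cur]{Cur} C. L. Curtis, \emph{An intersection theory count of the $SL_2(\CC)$-representations of the fundamental group of a $3$-manifold}, Topology 40 (2001); \emph{A $PSL(2,\CC)$ Casson invariant}, arXiv:math/0602022.
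\bibitem[Dav]{Dav} B. Davison, \emph{BPS cohomology in geometry and representation theory}, arXiv:2601.08004.
\bibitem[DM]{DM} B. Davison, S. Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. 221 (2020).
\bibitem[GS]{GS} S. Gunningham, P. Safronov, \emph{Skein modules via perverse sheaves}, arXiv:2612.40928.
\bibitem[Hat]{Hat} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982).
\bibitem[HT]{HT} T. Hausel, M. Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).
\bibitem[Jor]{Jor} D. Jordan, \emph{Langlands duality for skein modules of $3$-manifolds}, arXiv:2302.14734.
\bibitem[Joy]{Joy} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. 101 (2015).
\bibitem[JS]{JS} D. Joyce, Y. Song, \emph{A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
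\bibitem[KW]{KW} A. Kapustin, E. Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).
\bibitem[Kau]{Kau} \v{S}. Kaubrys, \emph{Cohomological Donaldson--Thomas theory for local systems on the $3$-torus}, arXiv:2409.16013.
\bibitem[Kin]{Kin} T. Kinjo, \emph{Multiplicative dimensional reduction}, arXiv:2511.16342.
\bibitem[KT]{KT} Y. Kojima, Y. Tachikawa, \emph{On homomorphisms from finite subgroups of $SU(2)$ to Langlands dual pairs of groups}, preprint, 2025.
\bibitem[Lee]{Lee} R. Lee, \emph{Semicharacteristic classes}, Topology 12 (1973).
\bibitem[MS]{MS} D. Maulik, J. Shen, \emph{Endoscopic decompositions and the Hausel--Thaddeus conjecture}, Forum Math. Pi 9 (2021).
\bibitem[NS]{NS} F. Naef, P. Safronov, \emph{Torsion volume forms}, arXiv:2308.08369.
\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).
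\bibitem[Rei]{Rei} M. Reineke, \emph{Cohomology of noncommutative Hilbert schemes}, Algebr. Represent. Theory 8 (2005).
\bibitem[Ses]{Ses} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).
\bibitem[SGA7]{SGA7} P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.
\bibitem[Sha]{Sha} P. B. Shalen, \emph{Representations of $3$-manifold groups}, in Handbook of geometric topology, North-Holland, 2002.
\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Non-commutative quasi-Hamiltonian spaces}, Contemp. Math. 450 (2008).
\bibitem[Yam]{Yam} D. Yamakawa, \emph{Geometry of multiplicative preprojective algebra}, Int. Math. Res. Pap. (2008).
\end{thebibliography}

\end{document}
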